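\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\co}{\colon\thinspace}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\T}{{\mathcal T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\cs}{cs}

\begin{document}

\title[A universal surgery model]{A universal surgery model with one essential double point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Freedman and Krushkal proved that the $4$-dimensional surgery problems which are $\pi_1$-null on one side of the kernel form a universal collection. We construct a single universal problem whose kernel consists of two embedded spheres and is $\pi_1$-null except at one intersection point. The exception cannot be removed, since $\pi_1$-null problems are solvable. Universality is proved by showing that the problem has no solution. A second problem of the same kind has two solutions which are $s$-cobordant but not homeomorphic relative to the boundary, so the $5$-dimensional topological $s$-cobordism conjecture is false.
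\end{abstract}

\maketitle

\section{Introduction}

Topological surgery in dimension four and the five-dimensional $s$-cobordism theorem both follow from the disk embedding theorem, which is available when the fundamental group is {\em good}. Freedman \cite{F0} proved that the trivial group is good. Groups of subexponential growth were added in \cite{FT, KQ}, and all amenable groups in the recent preprint \cite{K}. In the other direction, preprints of OpenAI \cite{O1, O2} announce that disk embedding fails in general, so that nonabelian free groups are not good. By \cite{KPT} this implies that the surgery conjecture and the $s$-cobordism conjecture (the two statements with no hypothesis on the group) cannot both be true. Which of them fails is left open in \cite{O1}.

A collection of surgery problems is {\em universal} if the solvability of its members is equivalent to the surgery conjecture. In the classical universal models \cite{CF, FQ} both halves of each hyperbolic pair are capped gropes. At the other extreme, a kernel represented by spheres whose union is {\em $\pi_1$-null} (every loop in it is contractible in the ambient manifold) can always be surgered \cite[Chapter 6]{FQ}. Freedman and Krushkal \cite{FK} showed that the {\em $1/2$-$\pi_1$-null} models, with a $\pi_1$-null sphere on one side and a capped grope on the other, are universal; see also \cite{FK0, FK2}. Their collection is infinite, and there is no bound on the number of essential double points. They asked whether it can be moved further towards the $\pi_1$-null case.

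We determine how far one can go. Call a surgery model {\em almost $\pi_1$-null} if its kernel is a single hyperbolic plane, represented by embedded framed spheres $A$ and $B$, and $(A\cup B)\smallsetminus\{q\}$ is $\pi_1$-null for some point $q\in A\cap B$.

\begin{thm}\label{main}
There is an almost $\pi_1$-null surgery model which has no solution. In particular, the surgery conjecture is false, and this one model is universal.
\end{thm}

Thus both sides of the kernel may be $\pi_1$-null, even embedded, and one essential double point is enough. The situation is summarized below.

\smallskip
\begin{center}
\begin{tabular}{l|l|l}
kernel & essential double points & status\\ \hline
two capped gropes & unbounded, on both sides & universal \cite{CF, FQ}\\
$1/2$-$\pi_1$-null & unbounded, on one side & universal \cite{FK}\\
almost $\pi_1$-null & one & universal (Theorem \ref{main})\\
$\pi_1$-null & none & solvable \cite{FQ}
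\end{tabular}
\end{center}
\smallskip

In contrast with \cite{FK}, universality is obtained here from an obstruction, and not by finding the model inside other problems. Combined with \cite[Theorem 1]{FK}, Theorem \ref{main} shows that some $1/2$-$\pi_1$-null model is unsolvable, so the reduction to $\pi_1$-null problems asked for there does not exist.

The same models also settle the uniqueness question. Theorem \ref{scob} gives an almost $\pi_1$-null model for which surgery on $A$ and surgery on $B$ are both solutions, and the two are not homeomorphic relative to the boundary. They cobound a smooth $s$-cobordism with one $2$-handle and one $3$-handle. Hence the $s$-cobordism conjecture is false as well.

The proofs build on the method of \cite{O1, O2}. There a $4$-manifold is cut along $3$-dimensional walls, each wall is given a Chern--Simons potential, and commutator relations in the pieces are shown to be contradictory by a calculation with truncated differential forms in characteristic $p$. We take these ideas from those papers, together with the use of a plumbing and of independently conjugated commutators. None of their results is assumed; what we need is proved below.

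That obstruction uses a single system of walls and is homological in nature. It cannot prove Theorem \ref{main}, because surgery on the embedded sphere $A$ already produces a manifold with the correct boundary and the correct homology over the group ring. Only its fundamental group is wrong. The new ingredient is a way of comparing different systems of walls. We assign a weight to each orientation of the graph dual to the walls. The weights have sum $1$, they vanish on orientations forbidden by the commutator relations, and when one wall is moved, weight can pass only between orientations which differ on that wall. For our models this produces invariants which do not depend on the walls.

The weights are constructed algebraically in section \ref{weights section}, and the models are described in section \ref{models section}. Section \ref{walls section} attaches weights to systems of walls. Section \ref{proof section} contains the proof of Theorem \ref{main}, and section \ref{scob section} treats $s$-cobordisms.

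\section{Truncated differential forms and weights}\label{weights section}

Throughout the paper $\m$ denotes the maximal ideal of the local ring at hand. A {\em potential} over a field $k$ is a finite-dimensional vector space with coordinates $z$, together with power series $S,\ell\in k[[z]]$ such that $S\in\m^2$. Let $E$ be a finite set and let $(\T_e,S_e,\ell_e)$, $e\in E$, be potentials. Introduce commuting parameters $t_e$ with $t_e^2=0$, and put
\[
\T=\bigoplus_e\T_e,\qquad \Psi_t=\sum_e\big(S_e(z_e)+t_e\,\ell_e(z_e)\big).
\]
A {\em splitting} is such a family of potentials together with formal maps $y^+(u,t)$ and $y^-(u')$ to $\T$, without constant terms, such that
\begin{equation}\label{vanishing}
\Psi_t(y^+)=0,\qquad \Psi_0(y^-)=0,
\end{equation}
and the linear parts of $y^+(u,0)$ and $y^-(u')$ are injective, with complementary images $\T^+,\T^-$.

Let $J^+$ be the ideal generated by the derivatives of $\Psi_t$ in the variables $z$, evaluated on $y^+$. Define $J^-$ in the same way from $\Psi_0$ and $y^-$. A subset $D\subset E$ is {\em $+$dead} if $\prod_{e\in D}t_e\in J^+$, and {\em $-$dead} if $\prod_{e\in D}\ell_e(y^-)\in J^-$. Let $\Pi$ be the projection of $\T$ onto $\T^+$ along $\T^-$, regarded as a block matrix indexed by $E$. Two splittings are {\em adjacent at $e$} if their potentials agree at all indices other than $e$, and their matrices $\Pi$ agree outside row and column $e$. The two spaces $\T_e$ may have different dimensions.

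\begin{proposition}\label{weights}
Suppose $k$ has characteristic $p>0$. One can assign to every splitting a function $w$ from the subsets of $E$ to $k$ so that:
\begin{enumerate}
\item[(a)] $\sum_I w(I)=1$;
\item[(b)] $w(I)=0$ if $I$ contains a $+$dead set or $E\smallsetminus I$ contains a $-$dead set;
\item[(c)] if $w,w'$ belong to splittings adjacent at $e$, then for $e\notin I$
\[ w(I)+w(I\cup\{e\})=w'(I)+w'(I\cup\{e\}). \]
\end{enumerate}
\end{proposition}

For a graded subspace $K$ of a finite-dimensional complex, let $K^\flat$ be the space of cohomology classes of the cycles lying in $K$, and let $K^\perp$ be the annihilator of $K$ in the dual complex.

\begin{lemma}\label{flat}
$(K^\perp)^\flat=(K^\flat)^\perp$.
\end{lemma}

\begin{proof}
The inclusion $\subset$ is clear. An element of $(K^\flat)^\perp$ is a functional on cycles which kills the boundaries and the cycles in $K$. Extend it by zero on $K$, and then arbitrarily. The result is a cycle of the dual complex lying in $K^\perp$.
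\end{proof}

\begin{proof}[Proof of Proposition \ref{weights}]
The first two steps follow \cite{O1, O2}.

{\em Step 1. Forms.} Let $\Omega_e$ be the de Rham complex of $k[z_e]$ modulo the $p$-th powers of the coordinates, and let $\Omega=\bigotimes\Omega_e$. Let $\int\co\Omega\to k$ extract the coefficient of $\bigwedge_j z_j^{p-1}dz_j$; it kills exact forms. For $f\in\m$ we have $f^p=0$, and $\omega(f)=f^{p-1}df$ is closed. If $f,f'\in\m$ then $\omega(ff')=0$, and $\omega(f+f')-\omega(f)-\omega(f')$ is the differential of the integer polynomial $((f+f')^p-f^p-f'^p)/p$. So the class of $\omega(f)$ depends only on the linear part of $f$, and does so $p$-linearly. By the one-variable case, $H(\Omega,d)$ is the exterior algebra on the $\omega(z_j)$. (This is Cartier's isomorphism.) In particular, for independent linear functions $f_j$ the class of $\bigwedge\omega(f_j)$ is determined, up to a nonzero scalar, by the subspace they cut out.

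The image of $y^-$ is cut out by functions $f_j$ which form part of a coordinate system. The form $\delta^-=\bigwedge\omega(f_j)$ is closed and is annihilated by every $f_j$ and $df_j$. Define $\delta^+_t$ in the same way from $y^+$, treating the $t_e$ as constants. By (\ref{vanishing}),
\[
d\Psi_0\wedge\delta^-=0,\qquad d\Psi_t\wedge\delta^+_t=0 .
\]
Put $b=\delta^-$ and $a(\eta)=\int\delta_0^+\wedge\eta$. Since $\T^+$ and $\T^-$ are complementary, $a(b)\neq0$.

{\em Step 2. Dead sets.} Let ${\mathcal E}_e$ be the cohomology of $(\Omega_e,dS_e\wedge)$. Both $d$ and multiplication by $\ell_e$ act on it; let $K_e$ be the kernel of $\ell_e$. The cohomology of $(\Omega,d\Psi_0\wedge)$ is $\bigotimes{\mathcal E}_e$. If $\iota_j$ denotes contraction with $\partial/\partial z_j$, then
\begin{equation}\label{koszul}
d\Psi_t\wedge\eta=0\quad\Longrightarrow\quad(\partial_j\Psi_t)\,\eta=d\Psi_t\wedge\iota_j\eta .
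\end{equation}
If $D$ is $-$dead, it follows that $\prod_{e\in D}\ell_e$ kills the class of $b$. Since $K_e^\perp$ is the image of the transpose of $\ell_e$, this says:
\begin{enumerate}
\item[$(-)$] as a functional on $\bigotimes{\mathcal E}_e^*$, $b$ kills every pure tensor whose factors for $e\in D$ lie in $K_e^\perp$.
\end{enumerate}
If $D$ is $+$dead, we claim:
\begin{enumerate}
\item[$(+)$] as a functional on $\bigotimes{\mathcal E}_e$, $a$ kills every pure tensor whose factors for $e\in D$ lie in $K_e\cap\ker d$.
\end{enumerate}
Set $t_e=0$ for $e\notin D$. For $e\in D$ a representative $\eta_e$ of the factor satisfies $\ell_e\eta_e=dS_e\wedge\xi$ and $d\eta_e=dS_e\wedge\zeta$ for some $\xi,\zeta$. Differentiating the first equation shows that $\eta_e+t_e(d\xi+\ell_e\zeta)$ is killed by $d(S_e+t_e\ell_e)\wedge$. So the tensor has a representative $\eta_0$ which extends to $\eta_t$ with $d\Psi_t\wedge\eta_t=0$. By (\ref{koszul}), $\delta_t^+\wedge\eta_t$ is annihilated by all $\partial_j\Psi_t$. It is also annihilated by the equations of the image of $y^+$, hence by $\prod_{e\in D}t_e$. Therefore $\delta_0^+\wedge\eta_0=0$.

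{\em Step 3. The weights.} Consider the complex $C_e=(\Omega_e[[\hbar]],\,dS_e\wedge{}+\hbar d)$, and let ${\mathcal L}_e$ be its cohomology modulo torsion. Like any finite free complex over $k[[\hbar]]$, it is a sum of complexes $k[[\hbar]]$ and $k[[\hbar]]\xrightarrow{\hbar^r}k[[\hbar]]$. Its Bockstein spectral sequence begins with $({\mathcal E}_e,d)$, reaches ${\mathcal L}_e/\hbar$ after finitely many pages, and commutes with tensor products and duals. Starting from $K_e$ and applying $\flat$ on each page, we get a graded subspace $K_e^\infty\subset{\mathcal L}_e/\hbar$.

Now $b$ is a cycle of $\bigotimes C_e$ and $a$ is a cycle of the dual complex, so they define cycles on every page. If a cycle kills a tensor product of subspaces, its class kills the tensor product of the subspaces obtained by applying $\flat$. By Lemma \ref{flat}, statements $(+)$ and $(-)$ therefore hold on the last page, with the subspaces $K_e^\infty$ and $(K_e^\infty)^\perp$ respectively.

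Choose, once for each potential, a degree-preserving idempotent $P_e$ of ${\mathcal L}_e$ whose image modulo $\hbar$ is $K_e^\infty$. Let $P_I$ act on $\bigotimes{\mathcal L}_e$ by $P_e$ in the factors $e\in I$ and by $1-P_e$ in the others. Define
\[
w(I)=a(P_I\,b)/a(b)\pmod\hbar .
\]
Then (a) holds because $\sum P_I=1$, and (b) follows from $(+)$ and $(-)$.

{\em Step 4. Adjacent splittings.} Invert $\hbar$. Let $\exp_p(x)=\sum_{i<p}x^i/i!$, and let $\varepsilon_e$ be the product of $\exp_p(\mu/\hbar)$ over the terms $\mu$ of $S_e$. Each $\mu$ has degree at least two, so $\omega(\mu)=0$, and hence $\hbar\,d\varepsilon_e=\varepsilon_e\,dS_e$. Multiplication by $\varepsilon_e$ thus identifies ${\mathcal L}_e[\hbar^{-1}]$ with $H(\Omega_e,d)\otimes k((\hbar))$. The restriction of $\varepsilon=\prod\varepsilon_e$ to the image of $y^-$ has zero differential. In a truncated polynomial ring this forces it to be constant, so $\varepsilon\delta^-=\delta^-$. Similarly $\varepsilon\delta_0^+=\delta_0^+$. Consequently $w(I)+w(I\cup\{e\})$ is the value at $\hbar=0$ of
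\begin{equation}\label{marginal}
\int[\delta_0^+]\wedge(P\otimes1)[\delta^-]\ \Big/\ \int[\delta_0^+]\wedge[\delta^-],
\end{equation}
where brackets denote de Rham classes and $P$ is a degree-preserving operator on the factors other than $e$. The operator $P$ is the same for both splittings.

Write $z$ for $z_e$ and $x$ for the remaining variables, and let $x'$ be a second copy of $x$. Integrating out $z$, put
\[
\Theta(x,x')=\int_z[\delta_0^+](x,z)\wedge[\delta^-](x',z).
\]
The numerator in (\ref{marginal}) is obtained from $\Theta$ by applying $P$ in the variables $x'$, setting $x'=x$ and integrating. The denominator is obtained in the same way without $P$. So it suffices to know $\Theta$ up to a nonzero scalar. The linear conditions $(x,z)\in\T^+$, $(x',z)\in\T^-$ are independent, and together they are equivalent to $(x,z)=\Pi(x-x',0)$. This system consists of equations expressing $z$ in terms of $x,x'$, and the equations $x=\Pi_0(x-x')$, where $\Pi_0$ is $\Pi$ without row and column $e$. Integration in $z$ removes the factors belonging to the first group. Thus $\Theta$ is, up to a nonzero scalar, the class of the subspace $x=\Pi_0(x-x')$, which is the same for both splittings. This proves (c).
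\end{proof}

\section{Surgery problems}\label{models section}

Our models are compact smooth oriented $4$-manifolds $N$ with free fundamental group, such that $\pi_1\partial N\to\pi_1N$ is onto and $N\simeq\bigvee S^1\vee S^2\vee S^2$. The two $2$-spheres are represented by embedded framed spheres $A,B$ whose equivariant intersection number is a group element, up to sign. Attaching $3$-cells along $A$ and $B$ gives $X\simeq\bigvee S^1$. As usual (cf. \cite[Section 11.6]{FQ}), $(X,\partial N)$ is a Poincar\'e pair and $N\to X$ is a degree one normal map with vanishing Wall obstruction. By a {\em solution} we mean a compact topological $4$-manifold $V$ with $\partial V=\partial N$ such that $\partial N\to X$ extends to a homotopy equivalence $V\to X$. The surgery conjecture implies that a solution exists.

Let $Z=\natural^3(S^1\times D^3)$ and $Q=\partial Z$, with free generators $h_0,h_1,h_2$ of $\pi_1Q$. Define a representation $\rho$ into $\SL_2(\C)$ by
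\[
\rho(h_0)=1,\qquad\rho(h_1)=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\rho(h_2)=\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]
The adjoint action on $\g={\mathfrak{sl}}_2(\C)$ is irreducible, so by Burnside's theorem there is a finite set ${\mathcal C}\subset\langle h_1,h_2\rangle$ such that $\Ad\rho({\mathcal C})$ spans $\End\g$. Let $U=U_a\cup U_b$ be an unlink in a ball around the basepoint of $Q$, with meridians $a,b$. For $y\in\{a,b\}$ put
\[
{\mathcal C}_y=\{\,c\,h_0^j\,y\,h_0^{-j}c^{-1}\ :\ c\in{\mathcal C},\ j=0,1,2\,\}\subset\pi_1(Q\smallsetminus U).
\]
The model depends on a set ${\mathcal R}$ of pairs of such elements. We will use
\[
{\mathcal R}_1=({\mathcal C}_a\cup{\mathcal C}_b)\times({\mathcal C}_a\cup{\mathcal C}_b),\qquad{\mathcal R}_2={\mathcal C}_a\times{\mathcal C}_b .
\]

For each $r=(x,x')\in{\mathcal R}$ add a small split unknot $\gamma_r$ near the basepoint, and let $\gamma=\bigcup\gamma_r$. Band together five meridian disks, representing in order $a,b,x,x'$ and a meridian $g_r$ of $\gamma_r$, using short bands for $a$, $b$ and $g_r$. Thickening gives disjoint cylinders $D^2\times[0,1]$, one for each $r$, each meeting $U\cup\gamma$ in five vertical strands with these meridians $x_1,\ldots,x_5$. In each cylinder replace the trivial braid with the pure braid $\tau$ in which strands $2,\ldots,5$ stay vertical and strand $1$ travels around them along
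\begin{equation}\label{word}
\big[[x_2,x_3],[x_4,x_5]\big].
\end{equation}
The braid $\tau$ is Brunnian: deleting any strand makes it trivial. Let $L=L_a\cup L_b$ be the link obtained from $U$. The unlink $\gamma$ is unchanged. Putting dots on it gives a $1$-handlebody $Z'$, with $\pi_1Z'$ free on the $h_i$ and $g_r$, and $L\subset\partial Z'$.

\begin{lemma}\label{link}
{\rm(a)} $L_a$ and $L_b$ bound embedded disks $D_a,D_b\subset Z'$ inducing the zero framings, with $D_a\cdot D_b=0$ and with $\pi_1$-null union.

{\rm(b)} If ${\mathcal R}={\mathcal R}_2$, each component of $L$ is null-homotopic in the complement of the other in $\partial Z'$.

{\rm(c)} An isotopy of $Q$ supported in the cylinders carries $L$ to $U$, and carries $\gamma_r$ to a curve in the conjugacy class of $\lambda(a,b,x,x')$. Here $\lambda(x_1,\ldots,x_4)$ is a word which becomes trivial when any one variable is set to $1$, and which equals $[[x_1,[x_2,x_3]],x_4]^{\pm1}$ modulo commutators of length five.
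\end{lemma}

\begin{proof}
(a) Put $s=[x_4,x_5]$. The word (\ref{word}) is the product of the conjugates of $x_2,x_2^{-1},x_2,x_2^{-1}$ by $1,x_3,sx_3,s$. So an isotopy of $L_a$, in which strand $1$ passes four times through strand $2$ in each cylinder, turns $L\cup\gamma$ back into $U\cup\gamma$. Cap off its track in a collar of $\partial Z'$ by disjoint disks. The signs of the intersections cancel. Their group elements are the four conjugators, which are trivial in $\pi_1Z'$ because $x_3$ and $x_4$ are.

(b) Let $i\neq j$. Since $\tau$ is Brunnian, it is isotopic to a braid in which only strand $i$ moves, along a word in the normal closure of $x_j$. So $\tau$ can be undone by crossing changes between strands $i$ and $j$. Apply this to strands $1,3$, which belong to $L_a$, and separately to strands $2,4$, which belong to $L_b$.

(c) Isotope $\tau$ so that only strand $5$ moves, and let $\lambda$ be the word it follows. The Brunnian property gives the first assertion about $\lambda$. By the cyclic symmetry of Milnor's invariants \cite{M}, the leading term of $\lambda$ is obtained from (\ref{word}) by moving the root of its commutator tree from $1$ to $5$. This gives the second assertion.
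\end{proof}

Attach zero-framed $2$-handles to $Z'$ along $L_a$ and $L_b$, and plumb them together at one point $q$. Call the result $N$, or $N_i$ if ${\mathcal R}={\mathcal R}_i$. The group $\pi_1N$ is free on the $h_i$, the $g_r$, and the loop $g$ which runs from the basepoint directly to $U_a$, through $q$, and directly back from $U_b$. The cores of the handles complete $D_a,D_b$ to embedded framed spheres $A,B$ with intersection number $\pm g$. Since $(A\cup B)\smallsetminus\{q\}$ deformation retracts to $D_a\cup D_b$, the manifold $N$ is an almost $\pi_1$-null model. Its boundary is the exterior of $L$ in $\partial Z'$, with the two boundary tori joined by a collar $T\times[0,1]$ which exchanges meridians and longitudes.

For comparison with \cite{FK}, one may instead attach unplumbed $2$-handles along $L$ and plumbed ones along its meridians. This gives a model with the same boundary, and so with the same solutions. It has a $\pi_1$-null Lagrangian, and in place of capped gropes its geometric duals are two embedded spheres which cross once.

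\section{Walls and Chern--Simons potentials}\label{walls section}

Let $\Gamma$ be a finite connected graph with edge set $E$, whose vertices have signs so that each edge joins a positive vertex to a negative one. For each vertex $v$ let $Y_v$ be the exterior of an unlink in a closed connected $3$-manifold. The unlink has one component for each edge $e$ at $v$, with meridian $m_{v,e}$. Glue the $Y_v$ along tori $T_e$, exchanging meridians and longitudes, to form a closed manifold $Y$. Let $M$ be a compact oriented $4$-manifold with boundary $Y$, smooth outside finitely many interior points. Assume that $M$ is homotopy equivalent to a graph and that $\pi_1Y\to\pi_1M$ is onto. Fix $\rho\co\pi_1M\to\SL_2(\C)$, trivial on each $T_e$.

A {\em wall system} is a collection of disjoint, connected, two-sided, smooth proper submanifolds $W_e\subset M$ with $\partial W_e=T_e$. It cuts $M$ into connected pieces $M_v\supset Y_v$, one for each vertex. Indeed, every piece abuts a wall and so contains some $Y_v$. A path from $Y_v$ to $Y_{v'}$ missing the walls is homotopic to a path in $Y$ with zero algebraic intersection with every $T_e$, which forces $v=v'$. Write $M^\pm$ and $Y^\pm$ for the unions over the vertices of one sign.

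In this section $R$ denotes a complete noetherian local $\C$-algebra with residue field $\C$. For $x\in\SL_2(R)$ let $\fa(x)$ be the ideal generated by the entries of $x-1$. A set $D$ of edges at $v$ is {\em dead at $v$} if
\[
\prod_{e\in D}\fa\big(\tilde\rho(m_{v,e})\big)=0
\]
for every $R$ and every $\tilde\rho\co\pi_1M_v\to\SL_2(R)$ which reduces to $\rho$. For example, $\{e\}$ is dead at $v$ if $m_{v,e}$ is null-homotopic in $M_v$. Given $I\subset E$, call the edges in $I$ {\em free} at their positive ends, and the other edges free at their negative ends. In this way subsets of $E$ correspond to orientations of $\Gamma$.

\begin{proposition}\label{wall weights}
Consider a finite sequence of wall systems, each differing from the preceding one in a single wall. There are a field $k$ and, for each system, a function $w$ from the subsets of $E$ to $k$, such that:
\begin{enumerate}
\item[(a)] $\sum_Iw(I)=1$;
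\item[(b)] $w(I)=0$ if the edges free at some vertex $v$ include a set dead at $v$;
\item[(c)] a step which changes $W_e$ preserves $w(I)+w(I\cup\{e\})$ for all $I\not\ni e$.
\end{enumerate}
\end{proposition}

The rest of the section deduces this from Proposition \ref{weights}. The construction of a splitting from one wall system follows the plan of \cite{O1}, with a different proof that the potentials are algebraic.

\subsection*{Complexes of forms}
Forms take values in the flat bundle with fiber $\g$ and holonomy $\Ad\rho$, and $\langle X,X'\rangle=\tr XX'$. Near the non-smooth points, $0$-forms are required to be parallel and other forms to vanish; the theorems of de Rham and Stokes are unaffected. Let $\sigma_e^\pm$ be a closed scalar $1$-form on $Y^\pm$, dual to the disk spanning component $e$ of the unlink and supported near it. The supports for different $e$ are disjoint. Fix a flat trivialization over $T_e$ and extend it over the supports of $\sigma_e^\pm$. Orient $W_e$ as part of $\partial M^+$, and choose signs so that $\int_{T_e}\sigma^+_e\wedge\sigma_e^-=1$.

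Let $L(W_e)$ be the complex of forms on $W_e$ whose pullback to $T_e$ lies in $\g\,\sigma_e^-$ (and so vanishes except in degree one). For $E'\subset E$ let $M'$ be $M$ cut open along the walls in $E'$. Let $L(M')$ be the complex of forms on $M'$ whose pullback to $Y^+$ is zero and whose pullback to $Y^-$ lies in $\bigoplus_{e\in E'}\g\,\sigma_e^-$. For $E'=E$ this is a direct sum $L(M^+)\oplus L(M^-)$. The {\em jump map} $L(M')\to\bigoplus_{e\in E'}L(W_e)$ is the difference of the restrictions from the two sides.

For a wall $W=W_e$ let $\widehat W$ be the Dehn filling over which $\sigma_e^-$ extends as a closed form. Fixing an extension, we regard elements of $L(W)$ as piecewise smooth forms on $\widehat W$.

\begin{lemma}\label{linear}
{\rm(a)} A class $\varphi\in H^2L(W)$ with $\int_W\langle\xi,\varphi\rangle=0$ for all $\xi\in H^1L(W)$ is zero.

{\rm(b)} The jump map is bijective on $H^1$ and injective on $H^2$.
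\end{lemma}

\begin{proof}
(a) The cohomology of the filling solid torus relative to a point is $\g\,\sigma_e^-$, so $L(W)$ computes the cohomology of $\widehat W$ relative to a point. Now use Poincar\'e duality in $\widehat W$.

(b) The source and target of the jump map contain the complexes of forms vanishing on $Y$ and on the $T_e$ respectively, and the map of quotients is an isomorphism. So the third term of its long exact sequence is the Mayer--Vietoris term $H^j(M,Y;\g)\cong H_{4-j}(M;\g)$. This vanishes for $j\leq2$.
\end{proof}

\subsection*{Connections}
A {\em connection} over $R$ is a $1$-form $\alpha$ with coefficients in $\m$, tensor products being $\m$-adically completed. Put
\[
F(\alpha)=d\alpha+\tfrac12[\alpha,\alpha],\qquad\cs(\alpha)=\tfrac12\langle\alpha,d\alpha\rangle+\tfrac16\langle\alpha,[\alpha,\alpha]\rangle,
\]
so that $d\cs(\alpha)=\frac12\langle F,F\rangle$. Fix a nonzero $X_0\in\g$. For a connection on a wall $W$ with boundary value $tX_0\sigma^++X\sigma^-$, where $t\in\m$ and $X\in\g\otimes\m$, define
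\[
\CS(\alpha)=\int_W\cs(\alpha)+\tfrac12\,t\langle X_0,X\rangle .
\]
Stokes' theorem gives its first variation:
\begin{equation}\label{variation}
\delta\CS=\int_W\langle\delta\alpha,F(\alpha)\rangle+\langle X_0,X\rangle\,\delta t .
\end{equation}
By the Bianchi identity, $\CS$ is invariant under the gauge group $\exp(L^0(W)\otimes\m)$.

We use Kuranishi families, as in \cite{GM}. Let $P$ be a wall, $M^+$ or $M^-$. Choose a decomposition $L^1(P)=dL^0\oplus{\mathcal H}\oplus C$, where $dL^0\oplus{\mathcal H}$ is the space of closed forms. Choose a linear map $G$ from all $2$-forms on $P$ to $C$, with $Gd=1$ on $C$. For $P=W_e$ or $M^+$ choose $1$-forms $\kappa_e$ with boundary values $X_0\sigma_e^+$. With $z$ the variable in ${\mathcal H}\cong H^1L(P)$, and $t_e^2=0$, define
\[
\alpha_P(z,t)=\sum t_e\kappa_e+z+c,\qquad c\in C\otimes\m,\qquad G\,F(\alpha_P)=0 .
\]
The sum has one term for a wall, runs over $E$ for $M^+$, and is empty for $M^-$. The last equation determines $c$ uniquely, by iteration, and it does so over any $R$.

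\begin{lemma}\label{minimal}
Let $P=M^\pm$, or let $P$ be a wall and set $t=0$. Let $J$ be the ideal generated by the coefficients of $F(\alpha_P)$, and let $r_i\in J$ give a basis of $J/\m J$. Then $F(\alpha_P)\equiv\sum r_i\varphi_i$ modulo $\m J$, where the $\varphi_i$ are closed and independent in $H^2L(P)$.
\end{lemma}

\begin{proof}
The boundary value of $\alpha_P$ is flat, so $\varphi_i\in L^2(P)$. The forms $\varphi_i$ are independent by the definition of $J$, and closed by the Bianchi identity. They are killed by $G$, which is injective on $dL^1=dC$. So no nonzero combination of them is exact.
\end{proof}

For a wall $W$ put $\Phi_W(z,t)=\CS(\alpha_W(z,t))$, and let $\xi_j$ be the basis of ${\mathcal H}$ dual to the coordinates $z_j$.

\begin{lemma}\label{comparison}
Let $\alpha$ be a connection on $W$ over $R$ with boundary value $tX_0\sigma^++X\sigma^-$, $t^2=0$, and suppose $F(\alpha)\equiv0$ modulo an ideal $J\subset\m$. There is $y\in{\mathcal H}\otimes\m$ such that $\alpha_W(y,t)$ is congruent modulo $J$ to a gauge transform of $\alpha$, and
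\[
\Phi_W(y,t)\equiv\CS(\alpha)\ \ \mathrm{mod}\ J^2,\qquad\partial_j\Phi_W(y,t)\equiv\int_W\langle\xi_j,F(\alpha)\rangle\ \ \mathrm{mod}\ \m J .
\]
\end{lemma}

\begin{proof}
Removing the component in $dL^0$ order by order, gauge transform $\alpha$ to the form $t\kappa+y+c'$ with $c'\in C\otimes\m$. This preserves $\CS(\alpha)$, and preserves $F(\alpha)$ modulo $\m J$. By uniqueness over $R/J$, the difference $\eta=\alpha_W(y,t)-\alpha$ lies in $C\otimes J$. The first congruence now follows from (\ref{variation}). By the same formula,
\[
\partial_j\Phi_W=\int_W\langle\partial_j\alpha_W,F(\alpha_W)\rangle\equiv\int_W\langle\xi_j,F(\alpha)+d\eta\rangle\pmod{\m J}.
\]
The term containing $d\eta$ vanishes by Stokes' theorem, since $\sigma^-\wedge\sigma^-=0$.
\end{proof}

Errors in $J^2$ are removed by a form of Tougeron's implicit function theorem \cite{T}.

\begin{lemma}\label{correction}
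Let $\Psi\in R[[y]]$, and let $J=(\partial_j\Psi(0))\subset\m$. Suppose $\Psi(0)\in J^2$ and the second derivatives of $\Psi$ at $0$ lie in $\m$. Then there is $y$ with entries in $J$ such that $\Psi(y)=0$ and $(\partial_j\Psi(y))=J$.
\end{lemma}

\begin{proof}
Let $\nu$ be the column of the $\partial_j\Psi(0)$. Write $\Psi(y)=\nu^TQ_0\nu+\nu^Ty+y^TQ_1(y)y$, where the matrix $Q_1(0)$ has entries in $\m$. The matrix equation $\Xi=-Q_0-\Xi^TQ_1(\Xi\nu)\Xi$ is solved by iteration. Then $y=\Xi\nu$ satisfies $\Psi(y)=0$, and $\partial_j\Psi(y)\equiv\nu_j$ modulo $\m J$.
\end{proof}

\subsection*{Algebraic potentials}
For a wall $W$ put $\beta=\alpha_W(z,0)$, with boundary value $X(z)\sigma^-$. Let $J_W\subset\m^2\subset\C[[z]]$ be the ideal of coefficients of $F(\beta)$. Let $\fa_W$ be generated by $J_W$ and the entries of $X(z)$. By (\ref{variation}) and Lemmas \ref{linear}(a) and \ref{minimal}, the derivatives of $\Phi_W(z,0)$ lie in $J_W$ and span $J_W/\m J_W$. So they generate $J_W$.

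\begin{lemma}\label{algebraic}
After a formal change of the variables $z$, depending on $t$ and tangent to the identity at $t=0$, one has
\[
\Phi_W=S(z)+t\big(\ell(z)+\epsilon(z)\big),
\]
where $S\in\m^3$ and $\ell\in\fa_W$ are algebraic power series, and $\epsilon\in\fa_W^2$.
\end{lemma}

\begin{proof}
Holonomy identifies gauge classes of flat connections in $L^1(W)\otimes\m$ with deformations of the representation $\rho$ of $\pi_1\widehat W$ (cf. \cite[Section 6]{GM}). Since $H^0L(W)=0$, each class meets ${\mathcal H}\oplus C$ exactly once. Thus $\C[[z]]/J_W$ is the completed local ring at $\rho$ of the scheme ${\rm Hom}(\pi_1\widehat W,\SL_2)$. Embed an affine neighborhood ${\mathcal X}$ of $\rho$ as a closed subscheme, with ideal ${\mathfrak i}$, of a smooth affine variety ${\rm Spec}\,{\mathcal O}$ with the same tangent space at $\rho$. After changing variables we may assume that the $z_j$ are \'etale coordinates on this variety and that $J_W={\mathfrak i}\,\C[[z]]$. Elements of ${\mathcal O}$ are then algebraic power series.

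We claim that $\Phi_W(z,0)=\int_{\widehat W}\cs(\beta)$ is congruent modulo $J_W^2$ to some $S\in{\mathcal O}$. The universal flat bundle on $\widehat W$ has constant transition matrices $g_{ij}\in\SL_2({\mathcal O}/{\mathfrak i})$ on a finite good cover. Choose functions $\chi_i$ subordinate to the cover with $\sum\chi_i^2=1$. The bundle is the image of the idempotent matrix $(\chi_i\chi_jg_{ij})$, and the connection induced by this idempotent along $\widehat W$ is the flat one. Lift it to an idempotent ${\mathsf e}$ over the ${\mathfrak i}$-adic completion of $C^\infty(\widehat W)\otimes{\mathcal O}$. Decompose the curvature ${\mathsf F}={\mathsf e}(d{\mathsf e})^2$ of the connection ${\mathsf e}\,d$ by bidegree in the completion of $\Omega^*(\widehat W)\otimes\Omega^*_{\mathcal O}$, and set
\[
\theta=\int_{\widehat W}\tr\,{\mathsf F}^{1,1}{\mathsf F}^{2,0}.
\]
This is a $1$-form in the ${\mathfrak i}$-adic completion of $\Omega_{\mathcal O}^*$. It is closed because $\tr{\mathsf F}^2$ is, and its coefficients lie in ${\mathfrak i}$ because those of ${\mathsf F}^{2,0}$ do.

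By Hartshorne's comparison theorem \cite[Theorem IV.1.1]{H}, this completed complex has the same cohomology as the analytic de Rham complex completed along ${\mathcal X}$, and the latter resolves the constant sheaf on ${\mathcal X}^{\rm an}$. So in the analytic complex $\theta$ has local primitives. They are locally constant on ${\mathcal X}^{\rm an}$, since $\theta\equiv0$ modulo ${\mathfrak i}$. Normalized to vanish at the points of ${\mathcal X}^{\rm an}$, they glue. The class of $\theta$ is therefore zero, and $\theta=d\widetilde S$ for some $\widetilde S$ in the ${\mathfrak i}$-adic completion of ${\mathcal O}$.

Now pass to $\C[[z]]$. Modulo $J_W$ the image of ${\mathsf e}$ is isomorphic to the bundle of $\rho$ with the connection $\beta$. Lift this to an isomorphism of bundles over $\C[[z]]$. The connection ${\mathsf e}\,d$ then has components $\beta'$ of type $(1,0)$ and $\eta$ of type $(0,1)$, with values in ${\mathfrak{gl}}_2$, and $\beta'\equiv\beta$ modulo $J_W$. We have ${\mathsf F}^{1,1}=d_z\beta'+d_{\beta'}\eta$, and the second term contributes nothing to $\theta$, by the Bianchi identity. The variation formula on the closed manifold $\widehat W$ gives
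\[
\theta=\pm\,d_z\!\int\cs(\beta'),\qquad\int\cs(\beta')\equiv\int\cs(\beta)\pmod{J_W^2}.
\]
Approximating $\pm\widetilde S$ modulo ${\mathfrak i}^2$ and adjusting a constant proves the claim.

Lemma \ref{correction}, applied to $\Phi_W(z+y,0)-S(z)$, gives a change of variables, congruent to the identity modulo $J_W$, after which $\Phi_W(z,0)=S$. By (\ref{variation}) the coefficient of $t$ in $\Phi_W$ is $\langle X_0,X(z)\rangle$ modulo $J_W$. The matrix $\exp X(z)$ is a holonomy, so modulo $J_W$ its entries lie in ${\mathcal O}$. Also $X\equiv\exp X-1$ modulo $\fa_W^2$. The coefficient of $t$ is therefore $\ell+\epsilon+\sum\zeta_j\partial_jS$, with $\ell\in{\mathcal O}\cap\fa_W$ and $\epsilon\in\fa_W^2$. The substitution $z\mapsto z-t\zeta$ removes the last term.
\end{proof}

\begin{proof}[Proof of Proposition \ref{wall weights}]
Fix the potential $(H^1L(W),S,\ell)$ of Lemma \ref{algebraic} once for each wall $W$ in the sequence. Consider one wall system, and let $J^\pm$ be the ideal of coefficients of $F(\alpha_{M^\pm})$. Apply Lemma \ref{comparison} to the restrictions of $\alpha_{M^\pm}$ to the walls. This gives formal maps $y^\pm$ to $\T=\bigoplus H^1L(W_e)$. At $t=0$ their linear parts are the restriction maps on $H^1L(M^\pm)$, which are injective with complementary images by Lemma \ref{linear}(b).

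The form $\cs(\alpha_{M^\pm})$ vanishes on $Y^\pm$. The boundary term in $\CS$ vanishes too, since $X=0$ on the positive side and $t=0$ on the negative side. By Stokes' theorem and Lemma \ref{comparison},
\[
\sum_e\Phi_{W_e}(y^\pm)\equiv\pm\tfrac12\int_{M^\pm}\langle F,F\rangle\equiv0\pmod{(J^\pm)^2}.
\]
By Lemmas \ref{linear}, \ref{minimal} and \ref{comparison}, the derivatives $\partial_j\Phi_{W_e}(y^\pm)$ lie in $J^\pm$ and span $J^\pm/\m J^\pm$, so they generate $J^\pm$. Lemma \ref{comparison} also shows that
\begin{equation}\label{pullback}
\fa_{W_e}(y^+)\subset J^++(t_e),\qquad\fa_{W_e}(y^-)\subset J^-+(\text{entries of }X_e),
\end{equation}
where $\sum X_e\sigma_e^-$ is the boundary value of $\alpha_{M^-}$.

Pass to the coordinates of Lemma \ref{algebraic}. By (\ref{pullback}), dropping the terms $t_e\epsilon_e$ changes the value on $y^+$ by an element of $(J^+)^2$, and the derivatives by elements of $\m J^+$. Now Lemma \ref{correction} corrects $y^\pm$, by elements of $J^\pm$, so that (\ref{vanishing}) holds. At $t=0$ we have $J^\pm\subset\m^2$, so the linear parts there are unchanged. The result is a splitting over $\C$, whose ideals in the sense of section \ref{weights section} are $J^\pm$.

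Modulo $J^\pm$ the connection $\alpha_{M^\pm}$ is flat. Up to inversion and conjugation, its holonomy on $m_{v,e}$ is $\exp(t_eX_0)$ if $v$ is positive and $\exp X_e$ if $v$ is negative. Hence a set dead at a positive vertex is $+$dead. By (\ref{pullback}), a set dead at a negative vertex is $-$dead.

Suppose two systems differ only in $W_e$, and let $M'$ be $M$ cut along the common walls. Let $x\in\bigoplus_{e'\neq e}\T_{e'}$. By Lemma \ref{linear}(b), $x$ is the jump of a unique class $\xi\in H^1L(M')$. For either choice of $W_e$, the restrictions of $\xi$ to $M^+$ and $M^-$ agree on $W_e$, so they give the decomposition of $(x,0)$ into components in $\T^+$ and $\T^-$. Thus the components of $\Pi(x,0)$ away from $e$ are the restrictions of $\xi$ to the positive sides of the common walls. They do not depend on $W_e$, so the two splittings are adjacent at $e$.

It remains to change the field. The identities (\ref{vanishing}), and the ideal memberships for the dead sets, form a finite system of equations given by algebraic power series. The unknowns are the maps $y^\pm$, the coefficients in the memberships, and multipliers of the $t_e^2$. By Artin's approximation theorem \cite[Theorem 1.10]{A}, a formal solution of such a system can be replaced with a solution in algebraic power series having the same constant and linear terms. Finitely many algebraic power series have all their coefficients in a finitely generated subring of $\C$ (Eisenstein's theorem). Take such a ring for the potentials and the solutions, and invert in it the determinants of the isomorphisms $\T^+\oplus\T^-\to\T$. It now contains the entries of the matrices $\Pi$. Its quotient by a maximal ideal is a finite field $k$, and reduction preserves splittings, dead sets and adjacency. Apply Proposition \ref{weights}.
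\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof section}

Let $V$ be a solution of $N_1$ or $N_2$. It is orientable, since $\partial V$ is orientable and $\pi_1\partial V\to\pi_1V$ is onto. It has a smooth structure in the complement of an interior point \cite[Theorem 8.2]{FQ}, which we may take to extend that of the $3$-manifold $\partial V$. Attach zero-framed $2$-handles to $V$ along the meridians $g_r$. These belong to a free basis of $\pi_1V$, so the result is homotopy equivalent to a wedge of four circles $h_0,h_1,h_2,g$. By Lemma \ref{link}(c), its boundary is the exterior of $U$ in $Q$ with the two tori identified. The curves $\gamma_r$ bound the cocores of the new handles. Extend $\rho$ by $\rho(g)=1$.

Take the $\Z/3\times\Z/2$ cover in which $h_0$ and $g$ generate the two factors and $h_1,h_2$ map to zero. The lifts of $T$ cut its boundary into two pieces, each the exterior of a six-component unlink. The dual graph $\Gamma_0$ has two vertices, one of each sign, and six edges. For a finite connected cover $\Gamma\to\Gamma_0$, let $V_\Gamma\subset M_\Gamma$ be the corresponding covers of $V$ and of $V$ with its $2$-handles. Then $M_\Gamma$ satisfies the hypotheses of section \ref{walls section}. At each vertex the edges are labeled $a_i,b_i$, $i\in\Z/3$, according to the lifts of $U_a,U_b$. An edge labeled $a_i$ at one end is labeled $b_i$ at the other.

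Call a map $f\co V_\Gamma\to\Gamma$ {\em admissible} if on the boundary it projects the lifts of $T\times[0,1]$ to the edges and collapses the remaining pieces to the vertices. Such maps exist: lift $V\to\bigvee S^1$ and collapse the lifts of all circles except $g$. An admissible map determines a wall system contained in $V_\Gamma$, as follows. Perturb $f$ slightly, relative to the boundary, so that it is smooth and transverse over the midpoints of the edges, and let $W_e$ be the component of the preimage containing $T_e$. If a singular disk with boundary in $Y_v$ is mapped to $v$ by $f$, then it lies in $M_v$.

\begin{lemma}\label{chain}
The wall systems of two admissible maps are joined by a finite sequence of wall systems in $V_\Gamma$, each differing from the preceding one in a single wall.
\end{lemma}

\begin{proof}
The maps are homotopic relative to the boundary, since $\Gamma$ is aspherical and $\pi_1\partial V_\Gamma\to\pi_1V_\Gamma$ is onto. Give the edges length one. Subdividing the homotopy and perturbing, we get a sequence of transverse maps in which consecutive maps are within distance $1/2$. For $e\neq e'$, the wall over $e$ of one map is then disjoint from the wall over $e'$ of the next. So the walls can be exchanged one at a time.
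\end{proof}

\begin{lemma}\label{dead}
Let $y,y'\in\{a,b\}$ and suppose ${\mathcal R}\supset{\mathcal C}_y\times{\mathcal C}_{y'}$. For any wall system in $V_\Gamma$ and any vertex $v$, a set of four distinct edges $\{a_i,b_i,y_j,y'_l\}$ is dead at $v$.
\end{lemma}

\begin{proof}
The lifts of the $\gamma_r$ in $Y_v$ bound cocores which miss the walls. Use the $i$-th lift of the basepoint. By Lemma \ref{link}(c), the four edges have based meridians $m_1,\ldots,m_4$ such that
\[
\lambda(m_1,\,m_2,\,c\,m_3\,c^{-1},\,c'm_4\,c'^{-1})=1\quad\text{in }\pi_1M_v\quad\text{for all }c,c'\in{\mathcal C}.
\]
Given $\tilde\rho$, put $X_s=\log\tilde\rho(m_s)$. The product ${\mathfrak b}$ of the four ideals $\fa(\tilde\rho(m_s))$ is generated by the values of all multilinear forms on $(X_1,\ldots,X_4)$. Every term in the expansion of $\log\lambda$ involves all four variables. So for each $X\in\g$ the relation gives
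\[
\big\langle X_1,\big[[X_2,\Ad\rho(c)X_3],[\Ad\rho(c')X_4,X]\big]\big\rangle\in\m{\mathfrak b}.
\]
Taking linear combinations, we may replace $\Ad\rho(c)$ and $\Ad\rho(c')$ with arbitrary endomorphisms of rank one. Since $[\g,\g]=\g$, it follows that
\[
\phi(X_3)\,\phi'(X_4)\,\langle X_1,\ad\xi'\ad\xi\,X_2\rangle\in\m{\mathfrak b}
\]
for all $\phi,\phi'\in\g^*$ and $\xi,\xi'\in\g$. In ${\mathfrak{sl}}_2$ one has $\ad\xi'\ad\xi=2(\tr\Xi-\Xi)$, where $\Xi=\xi\langle\xi',\cdot\rangle$. The map $\Xi\mapsto\tr\Xi-\Xi$ is invertible on $\End\g$, so these operators span $\End\g$. Hence ${\mathfrak b}=\m{\mathfrak b}$, and ${\mathfrak b}=0$ by Nakayama's lemma.
\end{proof}

We can now prove the theorem. Suppose that $N_1$ has a solution $V$. Any four edges at a vertex include a pair $a_i,b_i$, so by Lemma \ref{dead} they form a dead set. Let $\Gamma$ have $n$ vertices of each sign, and hence $6n$ edges. Apply Proposition \ref{wall weights} to a sequence as in Lemma \ref{chain}. If $w(I)\neq0$, at most three edges are free at each vertex, so $|I|\leq3n$ and $|E\smallsetminus I|\leq3n$. Thus $w$ is supported on sets with exactly $3n$ elements. At most one of $I$ and $I\cup\{e\}$ has this size, so by (c) {\em the function $w$ is the same for all systems in the sequence}.

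Let $\widetilde\Gamma$ be the universal cover of $\Gamma_0$, and let $\tilde f\co\widetilde V\to\widetilde\Gamma$ be the pullback of an admissible map. Fix an edge $e$ of $\widetilde\Gamma$, with ends $v^\pm$. Place the meridian $m_{v^\pm,e}$ in the interior of the piece of $\partial\widetilde V$ collapsed to $v^\pm$. It is trivial in $\pi_1N=\pi_1V$; this is where the fundamental group of $V$, and not only its homology, is used. So it bounds a singular disk $\Delta^\pm\subset\widetilde V$ which meets $\partial\widetilde V$ only along this curve.

The free group $\pi_1\Gamma_0$ is residually finite. Hence there is a finite cover $\Gamma$ such that a neighborhood $O$ of $\Delta^+\cup\Delta^-$ projects injectively to $V_\Gamma$. Choose a continuous function $\chi^\pm\co O\to[0,1]$ with compact support, equal to $1$ on $\Delta^\pm$, and vanishing at all points of $\partial\widetilde V$ not mapped to $v^\pm$. For $x\in O$, move $\tilde f(x)$ towards $v^\pm$ in the tree $\widetilde\Gamma$ by the fraction $\chi^\pm(x)$ of the distance. Projecting, and leaving the map unchanged outside the image of $O$, we get an admissible map $f^\pm\co V_\Gamma\to\Gamma$ which sends the image of $\Delta^\pm$ to a vertex.

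Keep the names $e,v^\pm$ for their images in $\Gamma$, and join the wall systems of $f^+$ and $f^-$ by Lemma \ref{chain}. In the first system $\{e\}$ is dead at $v^+$, so $w(I)=0$ whenever $e\in I$. In the last one $\{e\}$ is dead at $v^-$, so $w(I)=0$ whenever $e\notin I$. Therefore $w=0$, contradicting (a). \qed

\section{The $s$-cobordism conjecture}\label{scob section}

The conjecture asserts that a compact $5$-dimensional topological $s$-cobordism which is a product over the boundary is homeomorphic to a product, by a homeomorphism extending the given structure \cite{KPT}. Let $V_A$ and $V_B$ be obtained from $N_2$ by surgery on $A$ and on $B$ respectively.

\begin{thm}\label{scob}
The smooth manifolds $V_A$ and $V_B$ are solutions of the almost $\pi_1$-null model $N_2$. They are joined, relative to the boundary, by a smooth $s$-cobordism with one $2$-handle and one $3$-handle. No homeomorphism $V_A\to V_B$ is the identity on the boundary. In particular, the $s$-cobordism conjecture fails for a finitely generated free group.
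\end{thm}

\begin{proof}
The core of the handle attached to $L_b$, punctured at $q$, is a homotopy in $N_2\smallsetminus A$ from a meridian of $A$ to $L_b$. By Lemma \ref{link}(b), $L_b$ is null-homotopic there. So $\pi_1V_A\cong\pi_1N_2$, and likewise for $V_B$. Attach $3$-handles to $N_2\times[0,1]$ along $A\times0$ and $B\times1$. Read from $V_A$ to $V_B$, this cobordism has one $2$-handle and one $3$-handle, with incidence number $\pm g$. It is therefore an $s$-cobordism. It is homotopy equivalent to $X$, so both ends are solutions.

A meridian disk of $L_b$, pushed into $Z'$, is disjoint from $A$. The map $N_2\to S^1$ dual to $g$ may be chosen constant on $Z'$, and its restriction to the exterior of $A$ extends over $V_A$. Lifting, we obtain for $V_A$ an admissible map to $\Gamma_0$, in whose wall system each $\{b_i\}$ is dead at both vertices. In the same way $V_B$ has an admissible map for which each $\{a_i\}$ is dead at both vertices.

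Suppose $V_A$ and $V_B$ are homeomorphic relative to the boundary. Then both maps, with their null-homotopies, are defined on the cover of a single solution $V$. Join their wall systems by Lemma \ref{chain} and apply Proposition \ref{wall weights}. Label the six edges of $\Gamma_0$ as at the positive vertex, and put
\[
\mu(I)=|I\cap\{a_0,a_1,a_2\}|-|I\cap\{b_0,b_1,b_2\}|,\qquad\vartheta=\sum_{\mu(I)>0}w(I).
\]
If $\mu(I)=0$, then either $I$ or its complement contains at least two $a$'s and at least two $b$'s. Two of these edges form a pair $a_i,b_i$. So the free edges at one of the vertices include four of the form $\{a_i,b_i,a_j,b_l\}$, and $w(I)=0$ by Lemma \ref{dead}. Now $\mu(I)$ and $\mu(I\cup\{e\})$ differ by one. It follows that, for any $e$, $\vartheta$ is the sum of $w(I)+w(I\cup\{e\})$ over those pairs on which $\mu$ takes a positive value. By (c), $\vartheta$ is the same for all systems in the sequence.

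In the first system, $w(I)\neq0$ forces every edge to be free at the end where it carries a label $a_i$. So $w$ is supported on $I=\{a_0,a_1,a_2\}$, and $\vartheta=1$. In the last system $w$ is supported on $I=\{b_0,b_1,b_2\}$, and $\vartheta=0$. This contradiction proves the theorem.
\end{proof}

The free groups in Theorems \ref{main} and \ref{scob} have large rank, since each relation in ${\mathcal R}$ uses its own generator, and the boundary is essential to both proofs. We do not know whether the same statements hold for the free group of rank two, or whether there is an $s$-cobordism between closed $4$-manifolds which is not a topological product.

\begin{thebibliography}{99}

\bibitem{A} M. Artin, {\em Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969), 23--58.

\bibitem{CF} A. Casson and M. Freedman, {\em Atomic surgery problems}, Four-manifold theory (Durham, N.H., 1982), Contemp. Math. 35, Amer. Math. Soc., 1984, 181--199.

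\bibitem{F0} M. Freedman, {\em The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982), 357--453.

\bibitem{FK0} M. Freedman and V. Krushkal, {\em Engel relations in $4$-manifold topology}, Forum Math. Sigma 4 (2016), e22.

\bibitem{FK} M. Freedman and V. Krushkal, {\em Engel groups and universal surgery models}, J. Topol. 13 (2020); arXiv:1707.07800.

\bibitem{FK2} M. Freedman and V. Krushkal, {\em Universal surgery problems with trivial Lagrangian}, arXiv:1901.05951.

\bibitem{FQ} M. Freedman and F. Quinn, {\em Topology of $4$-manifolds}, Princeton Math. Series 39, Princeton University Press, 1990.

\bibitem{FT} M. Freedman and P. Teichner, {\em $4$-manifold topology I: Subexponential groups}, Invent. Math. 122 (1995), 509--529.

\bibitem{GM} W. Goldman and J. Millson, {\em The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988), 43--96.

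\bibitem{H} R. Hartshorne, {\em On the De Rham cohomology of algebraic varieties}, Publ. Math. IH\'ES 45 (1975), 5--99.

\bibitem{KPT} M. H. Kim, M. Powell and P. Teichner, {\em Round handle problem}, Pure Appl. Math. Q. 17 (2021), 237--247.

\bibitem{K} V. Krushkal, {\em $4$-manifold topology: amenable groups}, arXiv:2612.25285.

\bibitem{KQ} V. Krushkal and F. Quinn, {\em Subexponential groups in $4$-manifold topology}, Geom. Topol. 4 (2000), 407--430.

\bibitem{M} J. Milnor, {\em Isotopy of links}, Algebraic geometry and topology, Princeton University Press, 1957, 280--306.

\bibitem{O1} OpenAI, {\em A boundary-only obstruction to four-dimensional disk embedding}, preprint, 24 September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, {\em A marked tensor obstruction to four-dimensional disk embedding}, preprint, 24 September 2026, github.com/openai/math.

\bibitem{T} J.-C. Tougeron, {\em Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.

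\end{thebibliography}

\end{document}
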